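# Heawood–Kühnel inequalities for arbitrary simplicial complexes and the covering type of manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Borghini and Minian proved that Heawood's lower bound on the number of vertices of a triangulated surface holds for every simplicial complex homotopy equivalent to the surface. We extend this to all dimensions. Kühnel's inequalities for triangulated manifolds hold for every finite simplicial complex, once Betti numbers are replaced by ranks of mod 2 cup product pairings. The middle-dimensional inequality holds over every field. A complex attaining one of these bounds with nonzero rank is itself a neighborly homology manifold. As applications, the K3 surface has covering type 16, the product $S^2\times S^2$ has covering type 11, and we determine the covering type of all sphere bundles over the circle.

## 1. Introduction

### 1.1. Previous results

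The covering type $\operatorname{ct}(X)$ was introduced by Karoubi and Weibel [KW]. For a space with the homotopy type of a finite complex, it is the least number $n$ of vertices of a simplicial complex homotopy equivalent to $X$ [BM, GMP].

The main theorem of Borghini and Minian [BM] says that, for a closed surface $M$, the number $n=\operatorname{ct}(M)$ satisfies Heawood's inequality
$$(n-3)(n-4)\ge 6\,b_1(M;\mathbb F_2).\tag{1}$$
Their proof counts edges and triangles in a subcomplex and is specific to dimension two.

In higher dimensions the known general bounds are of two kinds.

* **Betti numbers.** One has $b_j\le\binom{n-1}{j+1}$, which is sharp for wedges of spheres [KW, GMP].
* **Long products and related obstructions.** Govc, Marzantowicz and Pavešić [GMP], extending Arnoux and Marin [AM], showed that a nonzero product of classes of degrees $i_1\le\dots\le i_s$ forces $n\ge i_1+2i_2+\dots+si_s+s+1$. One more vertex is needed if the degrees are not all equal. Recently Frick, Hosseini, Myzelev, Narnapatti and Vasileuski [FHMNV] proved $n\ge\exp(\Omega(\sqrt d))$ for projective spaces, tori and many other $d$-manifolds. In a fixed dimension, these bounds do not grow with the Betti numbers.

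Much more is known for an $n$-vertex *triangulation* of a closed $d$-manifold. Kühnel conjectured [Lut, Conjecture 18] that
$$\binom{d+2}{j+1}b_j\le\binom{n-d-2+j}{j+1}\qquad(1\le j<d/2),\tag{2}$$
$$\binom{2k+1}{k+1}b_k\le\binom{n-k-2}{k+1}\qquad(d=2k).\tag{3}$$
For $k=1$, inequality (3) is (1). For orientable homology manifolds, Novik and Swartz [NS1, NS2] proved (3) and the case $j=1$ of (2). They reduced the other cases to the Lefschetz property of vertex links, which is now available [Adi, PP]. These proofs use that links are homology spheres, so they do not apply to covering type.

### 1.2. New results

Let $K$ be any finite simplicial complex with $n$ vertices, of any dimension. Let $\mathbb F$ be a field, $d\ge2$, and $\mu\in H_d(K;\mathbb F)$. For $1\le j\le d-1$, let $r_j$ be the rank of the pairing
$$H^j(K;\mathbb F)\times H^{d-j}(K;\mathbb F)\to\mathbb F,\qquad(\alpha,\alpha')\mapsto\langle\alpha\cup\alpha',\mu\rangle ,$$
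and put
$$\gamma_j=\binom{n-d-2+j}{j+1}.$$
Terms with $r_j=0$ are omitted from the sums below. If some $r_j>0$, then $n\ge d+3$, so all $\gamma_j$ are positive.

**Theorem A.** *Over every field,*
$$\sum_{j=1}^{d-1}\binom{d+1}{j+1}\frac{r_j}{\gamma_j}\le1 .$$
*In particular, (3) holds with $r_k$ in place of $b_k$.*

**Theorem B.** *Over $\mathbb F_2$,*
$$\sum_{1\le j<d/2}\binom{d+2}{j+1}\frac{r_j}{\gamma_j}\;+\;\binom{d+1}{d/2+1}\frac{r_{d/2}}{\gamma_{d/2}}\le1,$$
*where the last term is present only for even $d$. In particular, (2) holds with $r_j$ in place of $b_j$.*

A complex is *$s$-neighborly* if any $s$ vertices span a face. It is a *closed $\mathbb F$-homology $d$-manifold* if the link of each nonempty face $\sigma$ has the $\mathbb F$-homology of $S^{d-|\sigma|}$.

**Theorem C.** *Suppose that $r_j>0$ and that one of the following holds:*

1. *$d=2j$, the field is arbitrary, and $\binom{d+1}{j+1}r_j=\gamma_j$;*
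2. *$d>2j$, $\mathbb F=\mathbb F_2$, and $\binom{d+2}{j+1}r_j=\gamma_j$.*

*Then $K$ is a $(j+1)$-neighborly closed $\mathbb F$-homology $d$-manifold.*

The new feature of these theorems is that nothing is assumed about the local structure of $K$. They therefore give bounds on covering type.

**Corollary D.** *Let $M$ be a closed connected $d$-manifold with mod 2 Betti numbers $b_j$, where $d\ge2$. Then (2) and (3) hold for $n=\operatorname{ct}(M)$. Moreover, with $k=\lfloor d/2\rfloor$,*
$$\binom{d+2}{k+1}\sum_{j=1}^{d-1}b_j\le2\binom{n-d-2+k}{k+1}.\tag{4}$$
*The same inequalities hold for every $n$-vertex complex admitting a map to $M$ that is onto on $H_d(-;\mathbb F_2)$.*

The case $d=2$ recovers the theorem of Borghini and Minian. The bounds are attained in every dimension, and they give exact values.

**Corollary E.**

1. *The K3 surface has covering type $16$. Also*
$$\operatorname{ct}(S^2\times S^2)=11,\qquad \operatorname{ct}\big((S^2\times S^2)\#(S^2\times S^2)\big)=12,\qquad \operatorname{ct}(S^3\times S^3)=13.$$
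2. *For $d\ge3$, the Datta–Singh $d$-manifolds [DS], which have $b_1=d^2+5d+6$, have covering type $d^2+5d+5$.*
3. *Let $d\ge3$. The covering type of $S^{d-1}\times S^1$ is $2d+3$ for even $d$ and $2d+4$ for odd $d$. The covering type of the nonorientable $S^{d-1}$-bundle over $S^1$ is $2d+4$ for even $d$ and $2d+3$ for odd $d$.*

For comparison, the general bounds of §1.1 give $9$ for the three 4-manifolds and $12$ for $S^3\times S^3$. In part 3 they give $2d+3$, so the new cases are those with value $2d+4$.

We prove Theorem B only over $\mathbb F_2$. Over other fields, Theorem A gives (2) with the smaller constant $\binom{d+1}{j+1}$.

### 1.3. Method and sources

We map cocycles to explicit polynomials, which play the role of the socle elements found by Novik and Swartz for Buchsbaum complexes [NS1]. The main new step is Proposition 3.3. It constructs, for an arbitrary cycle $\mu$, a map from polynomials back to chains such that the composite is the cap product with $\mu$.

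We use three known tools and prove what we need about each:

* Brion's volume formula [Bri, KX];
* skeletal chains in the sense of Tay, White and Whiteley [TWW];
* the characteristic 2 Lefschetz argument of Papadakis and Petrotou [PP], extended to cycles in [APP].

Double complexes similar to the one in §3 appear in [AY].

## 2. Setup

Replace $K$ by its $d$-skeleton and $\mu$ by a representing cycle. This changes neither $n$ nor the $r_j$. We return to the original complex at the end of §6.

We may assume that some $r_j>0$. Then $n\ge d+3$, because a $d$-dimensional complex with at most $d+2$ vertices and a nonzero $d$-cycle is the boundary of a simplex.

Let $V$ be the vertex set and put $D=d+1$. Extend scalars to $\mathbb L=\mathbb F(a_{iv}:0\le i\le D,\ v\in V)$, where the $a_{iv}$ are indeterminates. Put
$$S=\mathbb L[x_v:v\in V],\qquad\theta_i=\sum_va_{iv}x_v,\qquad\Theta=\operatorname{span}(\theta_1,\dots,\theta_D).$$
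For $y\in S_1$, write $y_v$ for the coefficient of $x_v$. We have general position:

**(GP)** For every $D$-element set $F\subset V$, the map $\Theta\to\mathbb L^F$, $\theta\mapsto(\theta_v)_{v\in F}$, is bijective.

Write $x_\sigma=\prod_{v\in\sigma}x_v$. Let $I_\sigma$ be the ideal generated by the $x_\pi$ with $\pi\cup\sigma\notin K$. Thus $I=I_\emptyset$ is the Stanley–Reisner ideal, $S/I_v$ is the face ring of the closed star of $v$, and $x_\sigma I_\sigma\subset I$.

The ring $S/(I+\Theta S)$ is spanned by the squarefree monomials $x_\sigma$ with $\sigma\in K$. Indeed, suppose a monomial has support $\sigma\in K$ and is divisible by $x_v^2$. Choose $\theta\in\Theta$ whose coefficients on $\sigma$ agree with those of $x_v$. Replacing one factor $x_v$ by $x_v-\theta$ gives a combination of monomials with larger support, and we iterate.

Let $\iota_v$ be contraction of the exterior algebra $\Lambda S_1$ with the functional $y\mapsto y_v$. For a tuple $\sigma=(v_1,\dots,v_t)$, put
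$$\iota_\sigma=\iota_{v_1}\cdots\iota_{v_t},\qquad\omega_\sigma=\iota_\sigma(\theta_1\wedge\dots\wedge\theta_D)\in\Lambda^{D-t}\Theta .$$
By (GP), $\omega_\sigma\ne0$ for every face $\sigma$.

Oriented simplices $[\sigma]$, cochains, and the coefficients of $\mu=\sum_F\mu_F[F]$ are alternating in the vertices. In sums over sets, each set is given one ordering. The summands will not depend on that choice.

**Lemma 2.1 (volume formula).** *Let $P=\mathbb L[\theta_1,\dots,\theta_D]$. There is a $P$-linear map $\operatorname{tr}:S\to P$, homogeneous of degree $-D$, which vanishes on $I$ and satisfies $\operatorname{tr}(x_F)=\mu_F/\omega_F$ for all $d$-faces $F$.*

*Proof.* For a $d$-face $F$, (GP) identifies $P$ with $S/(x_v:v\notin F)$. Let $\pi_F:S\to P$ be the resulting homomorphism of $P$-algebras. In the fraction field of $P$, define
$$\operatorname{tr}(f)=\sum_F\frac{\mu_F\,\pi_F(f)}{\omega_F\,\pi_F(x_F)} .$$
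We only need to check that this is a polynomial.

If $F=(v,\tau)$, then $\omega_\tau\in\Theta$ and $\omega_\tau=\omega_F\,\pi_F(x_v)$. By (GP), the linear forms $\omega_\tau$ for distinct $(d-1)$-faces $\tau$ are not proportional. So the only possible poles are simple poles along $\omega_\tau=0$, and such a pole comes from the faces $F\supset\tau$.

Modulo $\omega_\tau$, all these $\pi_F$ agree with the restriction map
$$\pi_\tau:S\to S/(x_u:u\notin\tau)\cong P/(\omega_\tau).$$
Hence $\omega_\tau\operatorname{tr}(f)$ reduces to $\frac{\pi_\tau(f)}{\pi_\tau(x_\tau)}\sum_v\mu_{(v,\tau)}$. This is zero because $\partial\mu=0$. ∎

Let $E_m$ be the space of linear functionals on $S_{D-m}$ that vanish on $I+\Theta S$. Then $E=\bigoplus_m E_m$ is a graded $S$-module under $(fe)(g)=e(fg)$, and it is annihilated by $I+\Theta S$. Put
$$\varepsilon=\operatorname{tr}|_{S_D}\in E_0,\qquad J=\{f\in S:f\varepsilon=0\}.$$

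## 3. Recovering the cap product from polynomials

### 3.1. From polynomials to chains

For $0\le m\le d$ and $e\in E_m$, define
$$c(e)=\sum_{\sigma\in K,\ |\sigma|=D-m}e(x_\sigma)\,\omega_\sigma[\sigma]\ \in\ C_{d-m}(K;\Lambda^m\Theta).$$
The map $c$ is injective, since squarefree monomials span. Also $c(\varepsilon)=\mu$.

Each $c(e)$ is a reduced cycle. Indeed, the coefficient of $[\tau]$ in $\partial c(e)$ is $\sum_ve(x_vx_\tau)\iota_v\omega_\tau$. This is the contraction of $\omega_\tau$ with the functional $\theta\mapsto e(\theta x_\tau)$, which is zero on $\Theta$.

For a chain $z$ in the closed star of $v$, let $v*z$ be its cone. It is defined by $v*[\sigma]=[v,\sigma]$, which is $0$ if $v\in\sigma$. The cycle $c(x_ve)$ lies in the star of $v$, so
$$\partial\big(v*c(x_ve)\big)=c(x_ve).\tag{5}$$

Let $\mathcal C$ be the quotient of $C_\bullet(K;\Lambda\Theta\otimes S)$ in which the coefficient of $[\sigma]$ is reduced modulo $(x_u:u\notin\sigma)$. It carries two commuting differentials: the boundary $\partial$ and the Koszul differential
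$$\kappa=\sum_u\iota_u\otimes x_u .$$
Its part of polynomial degree $0$ is the ordinary chain complex $C_\bullet(K;\Lambda\Theta)$.

Let $\Theta_\sigma\subset\Theta$ consist of the forms whose coefficients on $\sigma$ vanish. It has dimension $D-|\sigma|$. By (GP), the $\kappa$-complex at $\sigma$ is the tensor product of $\Lambda\Theta_\sigma$ with the Koszul resolution of $\mathbb L$ over $\mathbb L[x_u:u\in\sigma]$. This gives:

**(K)** A $\kappa$-cycle of positive polynomial degree is a $\kappa$-boundary. A $\kappa$-cycle at $\sigma$ of polynomial degree $0$ and exterior degree greater than $D-|\sigma|$ is zero.

On the face $(v,\tau)$ we have $\kappa\omega_\tau=x_v\omega_{(v,\tau)}$. Therefore
$$\kappa\big(v*c(x_ve)\big)=x_v\,c(e)\quad\text{in }\mathcal C.\tag{6}$$

Fix $2\le m\le d$. A *staircase* for $f\in S_m$ is a sequence $s_1,\dots,s_m\in\mathcal C$ such that $s_t$ is a $(d-t+1)$-chain of exterior degree $t$ and polynomial degree $m-t$, and
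$$\kappa s_1=f\mu,\qquad\kappa s_{t+1}=\partial s_t\quad(1\le t<m).$$

**Lemma 3.1.** *Every $f\in S_m$ has a staircase, and the class $\beta(f)$ of $s_m$ modulo boundaries depends only on $f$. The resulting linear map*
$$\beta:S_m\to C_{d-m+1}(K;\Lambda^m\Theta)\big/\partial C_{d-m+2}(K;\Lambda^m\Theta)$$
*satisfies*
$$\beta(x_vg)=v*c(x_vg\varepsilon),\qquad\partial\beta(f)=c(f\varepsilon),\qquad\beta(\Theta S_{m-1})=0.$$

*Proof.* For $f=x_{v_1}\cdots x_{v_m}$, equations (5) and (6) show that
$$s_t=x_{v_{t+1}}\cdots x_{v_m}\,\big(v_t*c(x_{v_1}\cdots x_{v_t}\varepsilon)\big)$$
is a staircase. Existence in general follows by linearity.

For uniqueness, let $(s_t)$ be a staircase for $0$. We construct chains $z_t$ with $\kappa(s_t-\partial z_t)=0$, starting from $z_1=0$. If $t<m$, then (K) gives $s_t-\partial z_t=\kappa z_{t+1}$ for some $z_{t+1}$, and
$$\kappa(s_{t+1}-\partial z_{t+1})=\partial s_t-\partial(s_t-\partial z_t)=0 .$$
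Finally, $s_m-\partial z_m$ has polynomial degree $0$ and exterior degree $m$, and it lives on faces with $D-m+1$ vertices. By (K), $s_m=\partial z_m$.

The first two formulas follow from the explicit staircase. For $f=\theta g$ with $\theta\in\Theta$, take $s_1=(\theta\otimes g)\mu$ and $s_2=\dots=s_m=0$. This proves the third. ∎

### 3.2. From cocycles to polynomials

Let $m=j+1$ and let $\alpha$ be a $j$-cocycle of $K$. Extend $\alpha$ by zero to an alternating function on $V^m$. For $\eta\in\Lambda S_1$ and a $t$-tuple $\sigma$ with $0\le t\le m$, define
$$\psi_t(\sigma)=\sum_{|\tau|=m-t}\alpha(\sigma,\tau)\ \iota_\tau\eta\otimes x_\tau .$$
For $\eta\in\Lambda^mS_1$, the case $t=0$ is a polynomial:
$$\varphi(\eta\otimes\alpha):=\psi_0=\sum_{|\tau|=m}\alpha(\tau)\,(\iota_\tau\eta)\,x_\tau\in S_m .$$

**Lemma 3.2.** *For $1\le t\le m$, we have $(\delta\psi_{t-1})(\sigma)\equiv(-1)^{t-1}\kappa\psi_t(\sigma)$ modulo $I_\sigma$. Here $(\delta\psi_0)(v)=\psi_0$.*

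*Proof.* Let $\pi=(\pi_0,\dots,\pi_{m-t})$. The coefficient of $\iota_\pi\eta\otimes x_\pi$ in $\kappa\psi_t(\sigma)$ is $\sum_i(-1)^i\alpha(\sigma,\pi\setminus\pi_i)$. Hence
$$(\delta\psi_{t-1})(\sigma)+(-1)^t\kappa\psi_t(\sigma)=\sum_{|\pi|=m-t+1}(\delta\alpha)(\sigma,\pi)\ \iota_\pi\eta\otimes x_\pi .$$
The number $(\delta\alpha)(\sigma,\pi)$ vanishes whenever $\sigma\cup\pi\in K$. ∎

We record two consequences. First, if $\Theta'\subset S_1$ is a subspace and $\eta\in\Lambda^m\Theta'$, the case $t=1$ gives
$$\varphi(\eta\otimes\alpha)\in\Theta'S+I_v\quad\text{for every vertex }v.\tag{7}$$

Second, take $\eta\in\Lambda^j\Theta$ and put $w_v=\psi_1(v)\in S_j$. Then
$$w_u-w_v\in\Theta S+I_{\{u,v\}},\qquad\varphi\big((\eta\wedge y)\otimes\alpha\big)=\sum_vy_vx_vw_v\quad(y\in S_1).\tag{8}$$
The first statement is the case $t=2$. The second follows from the Laplace expansion
$$\iota_\tau(\eta\wedge y)=\sum_{i=1}^m(-1)^{i-1}y_{\tau_i}\,\iota_{\tau\setminus\tau_i}\eta .$$

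**Proposition 3.3.** *For $\eta\in\Lambda^m\Theta$,*
$$\beta\big(\varphi(\eta\otimes\alpha)\big)=\eta\otimes(\mu\cap\alpha).$$

*Proof.* Order $V$ and use the usual simplicial cap product. Regard $\psi_t$ as a $(t-1)$-cochain with values in $\Lambda^t\Theta\otimes S_{m-t}$. Let $s_t$ be the image of $\mu\cap\psi_t$ in $\mathcal C$.

If $\sigma$ and $\sigma'$ are faces of a common face of $K$, then $I_\sigma\subset(x_u:u\notin\sigma')$. So the congruences of Lemma 3.2 become equalities in $\mathcal C$ after capping with $\mu$. In particular, $\kappa s_1=\varphi(\eta\otimes\alpha)\mu$.

Since $\partial\mu=0$, the boundary formula for cap products gives
$$\partial s_t=(-1)^t\mu\cap\delta\psi_t=\mu\cap\kappa\psi_{t+1}=\kappa s_{t+1}.$$
Thus $(s_t)$ is a staircase, and its last term is $\eta\otimes(\mu\cap\alpha)$. ∎

The map $\mu\cap-:H^j(K)\to H_{d-j}(K)$ has rank $r_j$. Choose an $r_j$-dimensional space $Z^j$ of cocycles that it maps injectively into homology. Put $N_m=\ker\beta\subset S_m$.

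**Corollary 3.4.** *For $2\le m=j+1\le d$, the following hold.*

* **(N1)** $\Theta S_{m-1}\subset N_m\subset J_m$.
* **(N2)** *For every vertex $v$, we have $J_m\cap x_vS\subset N_m$. Consequently $I_m\subset N_m$ and $S_1J_{m-1}\subset N_m$.*
* **(N3)** *If $\xi\in\Lambda^m\Theta\otimes Z^j$, then $\varphi(\xi)\in J_m$, and $\varphi(\xi)\in N_m$ only if $\xi=0$.*

*Proof.* Statements (N1) and (N2) follow from the formulas of Lemma 3.1 and the injectivity of $c$. By Proposition 3.3, $\beta(\varphi(\xi))$ is a homology class, and it is nonzero when $\xi\neq0$. Since it is represented by a cycle, $c(\varphi(\xi)\varepsilon)=0$. This proves (N3). ∎

## 4. A Lefschetz lemma over $\mathbb F_2$

This section is not needed for Theorem A or for case 1 of Theorem C. The lemma is a form of the Lefschetz theorem for cycles [PP, APP]. We prove it using the Parseval–Rayleigh identity; compare [APPS, KLS].

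**Lemma 4.1.** *Let $\mathbb F=\mathbb F_2$ and $\ell=\theta_0$.*

*(a) If $2i\le d$, $g\in S_i$ and $\ell g\varepsilon=0$, then $g\varepsilon=0$.*

*(b) Let $2i<d$, and let $e\in E_i$ satisfy $x_ve\in x_vS_i\varepsilon$ for all $v$. If $\ell e=0$, then $e=0$.*

*Proof.* Define an $\mathbb L$-linear functional $\Psi$ on $S_{2D}$ as follows. For a monomial $z$, put $\Psi(z^2)=\varepsilon(z)^2$. On monomials that are not squares, put $\Psi=0$.

Let $g$ be a form and $z$ a monomial with $g^2z\in S_{2D}$. In characteristic 2, the value $\Psi(g^2z)$ is $\varepsilon(g\sqrt z)^2$ if $z$ is a square, and $0$ otherwise.

We claim that
$$\varepsilon(f)=\Psi(\theta_1\cdots\theta_D\,f)\qquad(f\in S_D).\tag{9}$$
The right side vanishes on $I$, because a monomial and its square have the same support. It vanishes on $\Theta S$ by the preceding paragraph, applied with $g=\theta_1,\dots,\theta_D$. So it suffices to check $f=x_F$ for a $d$-face $F$.

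The only monomial $z$ of degree $D$ for which $zx_F$ is a square is $x_F$. Its coefficient in $\theta_1\cdots\theta_D$ is a permanent, which equals the determinant $\omega_F$. Hence the right side of (9) is
$$\omega_F(\mu_F/\omega_F)^2=\mu_F/\omega_F,$$
because $\mu_F\in\mathbb F_2$. This proves (9).

Now let $g\in S_i$, and let $\sigma\subset\tau$ with $|\tau|=D-i$ and $|\sigma|=d-2i$. By (9),
$$\varepsilon(\ell x_\sigma g^2)=\sum_{(v_0,\dots,v_D)\in V^{D+1}}a_{0v_0}\cdots a_{Dv_D}\,\Psi(g^2x_\sigma x_{v_0}\cdots x_{v_D}).$$
Each value of $\Psi$ here is a square in $\mathbb L$. The coefficients are distinct squarefree monomials in the indeterminates, so they are linearly independent over the subfield of squares. A term with $x_{v_0}\cdots x_{v_D}=x_\sigma x_{\tau\setminus\sigma}^2$ has $\Psi$-value $\varepsilon(gx_\tau)^2$. Therefore
$$\varepsilon(\ell x_\sigma g^2)=0\ \Longrightarrow\ \varepsilon(gx_\tau)=0.\tag{10}$$

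Part (a) follows by applying (10) to every $\tau$.

For (b), given $\tau$, choose $\sigma\subset\tau$ as above. It is nonempty, so we can pick $v\in\sigma$ and write $x_ve=x_vg\varepsilon$. Then $\varepsilon(\ell x_\sigma g^2)=e(\ell x_\sigma g)=0$. By (10), $e(x_\tau)=\varepsilon(gx_\tau)=0$. ∎

## 5. Proof of Theorems A and B

Let $\ell$ be either a variable $x_v$ or the form $\theta_0$. Put
$$\Theta^+=\Theta\oplus\mathbb L\ell,\qquad T=S/\Theta^+S .$$
Then $T$ is a polynomial ring in $q=n-d-2\ge1$ variables, and $\dim T_{j+1}=\gamma_j$.

**Proposition 5.1.** *Let $m=j+1$. The map $\varphi:X_j\to S_m/(N_m+\ell S_j)$ is injective in each of the following cases.*

| Case | Field | $\ell$ | Range | $X_j$ |
|---|---|---|---|---|
| (i) | any | $x_v$ | $1\le j\le d-1$ | $\Lambda^m\Theta\otimes Z^j$ |
| (ii) | $\mathbb F_2$ | $\theta_0$ | $j=d/2$ | $\Lambda^m\Theta\otimes Z^j$ |
| (iii) | $\mathbb F_2$ | $\theta_0$ | $1\le j<d/2$ | $\Lambda^m\Theta^+\otimes Z^j$ |

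*Proof.* Suppose that $\varphi(\xi)-\ell g\in N_m$, with $\xi\in X_j$ and $g\in S_j$.

In cases (i) and (ii), (N1) and (N3) give $\ell g\in J_m$. In case (i), (N2) then gives $\ell g\in N_m$. In case (ii), Lemma 4.1(a) gives $g\in J_j$, so again $\ell g\in N_m$. Thus $\varphi(\xi)\in N_m$, and $\xi=0$ by (N3).

In case (iii), write $\xi=\xi_0+\xi_1\wedge\ell$ with $\xi_0\in\Lambda^m\Theta\otimes Z^j$ and $\xi_1\in\Lambda^j\Theta\otimes Z^j$. Let $w_v\in S_j$ be the polynomials attached to $\xi_1$ as in (8), by linearity.

Define a functional $e$ on monomials $z$ of degree $D-j\ge2$ by
$$e(z)=\varepsilon(zw_v)\qquad\text{for any }v\text{ with }x_v\mid z .$$
By the first part of (8), this does not depend on $v$. Thus $e(x_vf)=\varepsilon(x_vfw_v)$ for all $v$ and all $f\in S_{D-j-1}$. It follows that $e$ vanishes on $I+\Theta S$. So $e\in E_j$ and $x_ve=x_vw_v\varepsilon$.

By (N3) and the second part of (8), $\varphi(\xi)\varepsilon=\ell e$. Hence $\ell(e-g\varepsilon)=0$, and Lemma 4.1(b) gives $e=g\varepsilon$. So each $x_v(w_v-g)$ lies in $J_m$, and therefore in $N_m$ by (N2). Taking linear combinations, we get
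$$\varphi(\xi_1\wedge y)-yg\in N_m\qquad\text{for all }y\in S_1.$$

The choice $y=\ell$ gives $\varphi(\xi_0)\in N_m$, so $\xi_0=0$. The choices $y\in\Theta$ give $\varphi(\xi_1\wedge y)\in N_m$, so $\xi_1\wedge y=0$ for all $y\in\Theta$. Since $j<D$, this forces $\xi_1=0$. ∎

The next lemma is a standard weak form of Macaulay's theorem.

**Lemma 5.2.** *For every subspace $W\subset T_m$,*
$$\frac{\dim T_1W}{\dim T_{m+1}}\ge\frac{\dim W}{\dim T_m}.$$

*Proof.* Passing to leading monomials, we may assume that $W$ is spanned by monomials in the variables $y_1,\dots,y_q$. Give the pair $(z,y_iz)$ a weight equal to the exponent of $y_i$ in $y_iz$. Each monomial of $W$ sends total weight $m+q$. Each monomial of degree $m+1$ receives at most $m+1$. Finally, $\dim T_{m+1}/\dim T_m=(m+q)/(m+1)$. ∎

*Proof of Theorems A and B.* For Theorem A, fix a vertex $v$ and use case (i) for $1\le j\le d-1$. For Theorem B, take $\ell=\theta_0$ and use cases (ii) and (iii) for $1\le j\le d/2$.

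With $m=j+1$, let $U_m\subset W_m\subset T_m$ be the images of $N_m$ and $N_m+\varphi(X_j)$. Proposition 5.1 gives
$$\dim W_m=\dim U_m+\dim X_j .$$

For $m<d$ we have $T_1W_m\subset U_{m+1}$. Indeed, $S_1N_m\subset N_{m+1}$ by (N1) and (N2). Also $S_1\varphi(X_j)\subset\Theta^+S+I$ by (7), and $I_{m+1}\subset N_{m+1}$.

Lemma 5.2 now yields
$$\frac{\dim U_{m+1}}{\dim T_{m+1}}\ge\frac{\dim W_m}{\dim T_m}=\frac{\dim U_m}{\dim T_m}+\frac{\dim X_j}{\gamma_j}.$$
Iterate this, and use $\dim W_m\le\dim T_m$ for the last value of $m$. We obtain $\sum_j\dim X_j/\gamma_j\le1$, which is the stated inequality in each case. ∎

## 6. Proof of Theorem C

Let $Q=S/\Theta S$. This is a polynomial ring in $n-D\ge2$ variables. It is the coordinate ring of the common zero set $\Theta^\perp\subset\mathbb L^V$ of $\Theta$.

By (GP), a nonzero element of $\Theta$ has at least $n-D+1\ge3$ nonzero coefficients. So the $x_v$ are nonzero and pairwise nonproportional in $Q$. By genericity, $\theta_0$ is not proportional to any of them.

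**Lemma 6.1.** *Fix $v\in V$ and $0\le t\le d$. Let $f_u\in Q_t$, for $u\in V$, satisfy $\sum_u\theta_uf_u=0$ for all $\theta\in\Theta$. Suppose that $x_u\mid f_u$ for all $u\ne v$. Then there is $z\in Q_{t-1}$ with $f_u=x_uz$ for all $u$. Here $Q_{-1}=0$.*

*Proof.* Write $f_u=x_uz_u$ for $u\neq v$. Fix distinct $u,u'\ne v$.

For each $(d-1)$-element set $\tau\subset V\setminus\{u,u',v\}$, put $G=\tau\cup\{u,u',v\}$. Then $|G|=D+1$. By (GP), the vectors of $\Theta^\perp$ supported in $G$ form a line. It is spanned by a vector $p_\tau$ whose support is exactly $G$.

The vector $(f_w(p_\tau))_{w\in V}$ lies in $\Theta^\perp$ and is supported in $G$. So it is a multiple of $p_\tau$, which gives $z_u(p_\tau)=z_{u'}(p_\tau)$.

The number of sets $\tau$ is $\binom{n-3}{d-1}=\dim Q_{d-1}$, and $x_\tau(p_{\tau'})\ne0$ exactly when $\tau=\tau'$. Thus evaluation at the points $p_\tau$ is injective on $Q_{d-1}$. Applying this to $x_v^{d-t}(z_u-z_{u'})$ shows that all the $z_u$ equal one element $z$.

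Finally, choose $\theta\in\Theta$ with $\theta_v\ne0$. The relation $\sum_u\theta_u(f_u-x_uz)=0$ gives $f_v=x_vz$. ∎

Assume the hypotheses of Theorem C and put $m=j+1$. In case 1, use Proposition 5.1(i) with any $\ell=x_v$. In case 2, use Proposition 5.1(iii) with $\ell=\theta_0$. Then $X_j$ injects into a quotient of $T_m$, and $\dim X_j=\dim T_m$. Hence
$$N_m\subset\Theta^+S,\qquad S_m=\varphi(X_j)+\Theta^+S_j.\tag{11}$$

**Step 1: $N_m=\Theta S_j$.**

In case 1, (11) shows that an element of $N_m$ is divisible in $Q$ by all $n>m$ variables. So it is zero in $Q$.

In case 2, suppose $f\in N_m$ is nonzero in $Q$. By (11), $f=\ell^ag$ in $Q$, with $a\ge1$ and $\ell\nmid g$. Repeated use of Lemma 4.1(a) gives $g\varepsilon=0$. Then $x_v^ag\in N_m$ by (N2), so $\ell\mid x_v^ag$ in $Q$ by (11). This is a contradiction.

Step 1 has two consequences. Every monomial is nonzero in $Q$, and $I_m\subset N_m$. Hence $I_m=0$, which says that $K$ is $(j+1)$-neighborly. Moreover, for a form $f$,
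$$\deg f\le j\ \text{ and }\ x_vf\varepsilon=0\quad\Longrightarrow\quad f=0\text{ in }Q,\tag{12}$$
because $x_v^{m-\deg f}f\in N_m$ by (N2).

For each vertex $v$, define
$$A^v=S/(\Theta S+I_v),\qquad B^v=S/\{f:x_vf\varepsilon=0\}.$$
The algebra $B^v$ is a quotient of $A^v$, and it is nonzero by (12). The formula $(f,g)\mapsto\varepsilon(x_vfg)$ gives perfect pairings $B^v_i\times B^v_{d-i}\to\mathbb L$. So $B^v$ is Gorenstein with socle degree $d$. We will show that $A^v=B^v$.

**Step 2: $A^v_i=B^v_i$ for $i\le d-j$.**

For $i\le j$, both spaces equal $Q_i$ by (12). This settles case 1.

In case 2, (7) and (11) give $(A^v/\ell A^v)_m=0$. So $\ell:A^v_i\to A^v_{i+1}$ is surjective for all $i\ge j$. On the other hand,
$$\dim A^v_{d-j}\ge\dim B^v_{d-j}=\dim B^v_j=\dim A^v_j .$$
Therefore $A^v_{d-j}=B^v_{d-j}$, and
$$\ell:A^v_i\to A^v_{i+1}\ \text{ is bijective for }j\le i<d-j.\tag{13}$$
For $j\le i\le d-j$, multiplication by $\ell^{d-j-i}$ embeds the kernel of $A^v_i\to B^v_i$ in the corresponding kernel in degree $d-j$. The latter is zero.

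**Step 3: $A^v=B^v$.**

Let $E^v_t\subset E_t$ consist of the functionals vanishing on $I_v$. This is the dual space of $A^v_{D-t}$. By the perfect pairings, the dual of $B^v_{D-t}$ is the subspace $x_vS_{t-1}\varepsilon$. Since $A^v$ vanishes above degree $D$, it suffices to prove
$$E^v_t=x_vS_{t-1}\varepsilon\qquad\text{for all }v\text{ and all }t\ge0 .$$
Step 2 gives this for $t\ge j+1$. We proceed by downward induction on $t$, for all vertices at once.

Let $t\le j$ and $e\in E^v_t$. For each vertex $u$, we have $x_ue\in E^v_{t+1}\cap E^u_{t+1}$. By induction,
$$x_ue=x_vf_u\varepsilon=x_ug_u\varepsilon\qquad\text{for some }f_u,g_u\in S_t .$$
Put $h=x_vf_u-x_ug_u\in J_{t+1}$. We claim that $h=0$ in $Q$.

If $t<j$, this follows from (12). If $t=j$, Lemma 3.1 gives
$$\beta(h)=v*c(x_ue)-u*c(x_ue).$$
The right side is a cycle. It lies in the closed star of $v$, because $e(x_ux_\tau)\ne0$ implies $\tau\cup\{u,v\}\in K$. It has positive dimension and the star is a cone, so it is a boundary. Thus $h\in N_m$, and Step 1 proves the claim.

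Since $x_vf_u=x_ug_u$ in $Q$, we get $x_u\mid f_u$ in $Q$ for $u\ne v$. For $\theta\in\Theta$, the equation $\theta e=0$ and (12) give $\sum_u\theta_uf_u=0$ in $Q$.

By Lemma 6.1, there is $z$ with $f_u=x_uz$ in $Q$ for all $u$. Then every variable annihilates $e-x_vz\varepsilon$. This is a functional on $S_{D-t}$ with $D-t>0$, so it is zero. The induction is complete.

**Step 4: vertex links are homology spheres.**

Choose homogeneous elements $f_1,\dots,f_s$ of $S/I_v$ lifting a basis of $A^v$. By the graded Nakayama lemma, they generate $S/I_v$ over $P$.

The map $f\mapsto\operatorname{tr}(x_vf)$ is a $P$-linear map $S/I_v\to P$. Consider the matrix $\big(\operatorname{tr}(x_vf_af_b)\big)_{a,b}$ over $P$. Its constant term is the matrix of the perfect pairing on $B^v=A^v$. So its determinant is nonzero, and the $f_a$ are linearly independent over $P$.

Thus $S/I_v$ is free over $P$, and $\theta_1,\dots,\theta_D$ is a regular sequence on it. The quotient $B^v$ is Gorenstein. Hence $S/I_v=\mathbb L[\operatorname{lk}v][x_v]$ is Gorenstein, and so is the face ring $\mathbb L[\operatorname{lk}v]$.

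Since $x_v\varepsilon\ne0$, the formula for $\operatorname{tr}$ shows that $v$ lies in a face $F$ with $\mu_F\neq0$. So $\operatorname{lk}v$ has dimension $d-1$ and carries the nonzero cycle $\sum_\tau\mu_{(v,\tau)}[\tau]$. In particular it is not a cone.

A complex that is not a cone and has a Gorenstein face ring is a homology sphere: it and all its links have the homology of spheres of the appropriate dimensions [Sta, Theorem II.5.1]. This property is the same over $\mathbb L$ and over $\mathbb F$. So the $d$-skeleton of the original complex is a closed $\mathbb F$-homology $d$-manifold.

This skeleton is connected, since it is 2-neighborly. A connected closed homology $d$-manifold is a strongly connected pseudomanifold, so it cannot properly contain the boundary of a $(d+1)$-simplex. As $n\ge d+3$, the original complex has no $(d+1)$-faces and equals its $d$-skeleton. ∎

## 7. Covering types

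*Proof of Corollary D.* Let $f:K\to M$ be onto on $H_d(-;\mathbb F_2)$, and choose $\mu$ with $f_*\mu=[M]$. Naturality and Poincaré duality give $r_j\ge b_j$. So Theorem B gives (2) and (3).

For (4), we may assume that $b_j>0$ for some $1\le j\le d-1$. Put
$$\lambda_j=\binom{d+2}{j+1}\Big/\gamma_j=\prod_{i=0}^j\frac{d+2-i}{n-d-2+i}.$$
Since $b_j=b_{d-j}$ and $\binom{2k+2}{k+1}=2\binom{2k+1}{k+1}$, Theorem B gives
$$\sum_{j=1}^{d-1}\lambda_{\min(j,d-j)}\,b_j\le2 .$$

If $j<k$ and $b_j>0$, then $\lambda_j\le1$. The factors in the product decrease with $i$, so those with $i\ge j$ are at most $1$. Hence $\lambda_k\le\lambda_j$. It follows that $\lambda_k\sum_{j=1}^{d-1}b_j\le2$, which is (4). ∎

*Proof of Corollary E.*

**Part 1.** In dimension four, (3) reads $\binom{n-4}{3}\ge10\,b_2$. For $b_2=22,\,4,\,2$ this gives $n\ge16,\,12,\,10$, respectively. For $S^3\times S^3$ it reads $\binom{n-5}{4}\ge70$, so $n\ge13$.

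The K3 surface has a 16-vertex triangulation [CK]. The manifolds $S^2\times S^2$, $(S^2\times S^2)\#(S^2\times S^2)$ and $S^3\times S^3$ have triangulations with $11$, $12$ and $13$ vertices [Lut].

It remains to exclude a 10-vertex complex $K\simeq S^2\times S^2$. By Theorem C over $\mathbb Q$, such a $K$ is a 3-neighborly rational homology 4-manifold. Homology spheres of dimension at most two are spheres. So the vertex links of $K$ are orientable combinatorial 3-manifolds with nine vertices.

The only nine-vertex combinatorial 3-manifold that is not a sphere is nonorientable [AS]. Thus $K$ is a 3-neighborly combinatorial 4-manifold with ten vertices. Kühnel and Lassmann proved that no such manifold exists [KL].

**Part 2.** These manifolds have triangulations with $d^2+5d+5$ vertices [DS]. Inequality (2) with $j=1$ gives
$$\binom{n-d-1}{2}\ge\binom{d+2}{2}(d+2)(d+3)=\binom{(d+2)^2}{2}.$$
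Hence $n\ge d^2+5d+5$.

**Part 3.** We use the following results from [BD1]. For $d\ge3$ there is a unique $(2d+3)$-vertex triangulation of a non-simply connected closed $d$-manifold, namely Kühnel's. It triangulates $S^{d-1}\times S^1$ for even $d$ and the nonorientable bundle for odd $d$. In each dimension, the other bundle has a triangulation with $2d+4$ vertices.

Both bundles have $b_1=1$, so (2) gives $n\ge2d+3$. Let $K$ have $2d+3$ vertices and be homotopy equivalent to one of them. By Theorem C, $K$ is a closed $\mathbb F_2$-homology $d$-manifold.

If $d=3$, its vertex links are 2-spheres. Suppose $d\ge4$. By Step 4 of §6, the Hilbert function of $A^v$ is the $h$-vector of $\operatorname{lk}v$. By (13), this $h$-vector has $h_1=h_2$. A normal pseudomanifold of dimension at least three with $h_1=h_2$ is a stacked sphere, by the equality case of the lower bound theorem (see [BD2]).

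So in all cases $K$ is a combinatorial manifold, and it must be Kühnel's triangulation. Orientability of closed manifolds is a homotopy invariant. Therefore the other bundle has covering type $2d+4$. ∎

## References

[Adi] K. Adiprasito, *Combinatorial Lefschetz theorems beyond positivity*, arXiv:1812.10454.

[AM] P. Arnoux, A. Marin, *The Kühnel triangulation of the complex projective plane from the view point of complex crystallography, II*, Mem. Fac. Sci. Kyushu Univ. Ser. A 45 (1991), 167–244.

[APP] K. Adiprasito, S. A. Papadakis, V. Petrotou, *Anisotropy, biased pairings, and the Lefschetz property for pseudomanifolds and cycles*, arXiv:2101.07245.

[APPS] K. Adiprasito, S. A. Papadakis, V. Petrotou, J. Steinmeyer, *Beyond positivity in Ehrhart theory*, arXiv:2210.10734.

[AS] A. Altshuler, L. Steinberg, *An enumeration of combinatorial 3-manifolds with nine vertices*, Discrete Math. 16 (1976), 91–108.

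[AY] K. Adiprasito, G. Yashfe, *The partition complex: an invitation to combinatorial commutative algebra*, Surveys in Combinatorics 2021, Cambridge Univ. Press.

[BD1] B. Bagchi, B. Datta, *Minimal triangulations of sphere bundles over the circle*, J. Combin. Theory Ser. A 115 (2008), 737–752.

[BD2] B. Bagchi, B. Datta, *Lower bound theorem for normal pseudomanifolds*, Expo. Math. 26 (2008), 327–351.

[BM] E. Borghini, E. G. Minian, *The covering type of closed surfaces and minimal triangulations*, arXiv:1712.02833.

[Bri] M. Brion, *The structure of the polytope algebra*, Tohoku Math. J. 49 (1997), 1–32.

[CK] M. Casella, W. Kühnel, *A triangulated K3 surface with the minimum number of vertices*, Topology 40 (2001), 753–772.

[DS] B. Datta, N. Singh, *An infinite family of tight triangulations of manifolds*, arXiv:1210.1045.

[FHMNV] F. Frick, K. Hosseini, E. Myzelev, A. Narnapatti, A. Vasileuski, *A topological Figiel–Lindenstrauss–Milman theorem and its applications*, arXiv:2609.10402.

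[GMP] D. Govc, W. Marzantowicz, P. Pavešić, *Estimates of covering type and the number of vertices of minimal triangulations*, arXiv:1710.03333.

[KL] W. Kühnel, G. Lassmann, *The unique 3-neighborly 4-manifold with few vertices*, J. Combin. Theory Ser. A 35 (1983), 173–184.

[KLS] K. Karu, M. Larson, A. Stapledon, *Differential operators, anisotropy, and simplicial spheres*, arXiv:2412.04561.

[KW] M. Karoubi, C. Weibel, *On the covering type of a space*, arXiv:1612.00532.

[KX] K. Karu, E. Xiao, *On the anisotropy theorem of Papadakis and Petrotou*, Algebr. Comb. 6 (2023).

[Lut] F. H. Lutz, *Triangulated manifolds with few vertices: combinatorial manifolds*, arXiv:math/0506372.

[NS1] I. Novik, E. Swartz, *Socles of Buchsbaum modules, complexes and posets*, Adv. Math. 222 (2009), 2059–2084.

[NS2] I. Novik, E. Swartz, *Applications of Klee's Dehn–Sommerville relations*, arXiv:0805.2773.

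[PP] S. A. Papadakis, V. Petrotou, *The characteristic 2 anisotropicity of simplicial spheres*, arXiv:2012.09815.

[Sta] R. P. Stanley, *Combinatorics and Commutative Algebra*, 2nd ed., Birkhäuser, 1996.

[TWW] T.-S. Tay, N. White, W. Whiteley, *Skeletal rigidity of simplicial complexes, I and II*, European J. Combin. 16 (1995).
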